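\documentclass{amsart}
\usepackage{amssymb}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Kl}{Kl}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Beyond the Weyl bound to prime modulus]{Beyond the Weyl bound
for all but $q^{\eps}$ characters to a prime modulus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11M06; Secondary 11L05, 11F66.}
\keywords{Dirichlet $L$-functions, Weyl bound, large values, Gauss sums,
cubic moment.}

\begin{abstract}
The estimate $\sum_{\chi \bmod q}|L(1/2+it,\chi)|^A\ll q^{A/6+\eps}$ is proved
for prime $q$ and bounded $t$, with an absolute constant $A$. It follows that
all but $q^{\eps}$ characters modulo $q$ satisfy the Weyl bound with a power
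saving. The main tool is a bound for bilinear forms in Gauss sums, over
arbitrary sets of characters, that passes the square-root barrier.
\end{abstract}

\maketitle

\section{Introduction}

Let $q$ be a prime, and let $\chi$ be a nonprincipal character modulo $q$.
Fix $T\ge1$ and put
\[
L^*(\chi):=\max_{|t|\le T}|L(1/2+it,\chi)|.
\]
The question we study is whether the exponent $\kappa$ in
\begin{equation}\label{sought}
L^*(\chi)\ll q^{\kappa+\eps}
\end{equation}
can be taken below the Weyl exponent $1/6$.

Much is known if the modulus is allowed to factor. The Weyl exponent for
suitable moduli goes back to Barban, Linnik, and Tshudakov~\cite{blt} and to
Heath-Brown~\cite{hb1}. Hiary~\cite{hiary} gave an explicit hybrid version for
powerful moduli. Mili\'cevi\'c~\cite{mil} went below $1/6$ for high prime
powers, and Irving~\cite{irving} did so for smooth moduli.

For prime $q$, Burgess~\cite{burgess} obtained $\kappa=3/16$. The zero-free
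half-plane $\Re s>7/8$ of \cite{openai} gives the same exponent by convexity.
The value $\kappa=1/6$ was reached by Conrey and Iwaniec~\cite{ci} for the
quadratic character, and by Petrow and Young~\cite{py1,py2} in general.

Heath-Brown's twelfth moment~\cite{hb2} shows that the zeta function can only
rarely come close to the Weyl bound. Analogues were proved by
Nunes~\cite{nunes} for smooth moduli, and by Mili\'cevi\'c and White~\cite{mw}
for powers of a fixed prime. The twelfth moment has since been improved by de
Faveri and Pandey~\cite{dfp}, and in the depth aspect by Miao and
Zhang~\cite{mz}. These works average over short intervals, or over cosets of
characters of smaller conductor. A prime modulus has no such cosets, and the
fourth moment leaves room for $q^{1/3}$ characters with
$L^*(\chi)\approx q^{1/6}$. We reduce $q^{1/3}$ to an arbitrarily small power.

\begin{corollary}\label{cor}
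Let $0<\theta\le1$ and let $q$ be prime. All but $O_{\theta,T}(q^{\theta})$
characters $\chi$ modulo $q$ satisfy
\[
|L(1/2+it,\chi)|\le q^{1/6-10^{-11}\theta},\qquad (|t|\le T).
\]
\end{corollary}

This is a consequence of our main theorem, which says that the Weyl bound holds
for the $\ell^A$ norm of the entire family.

\begin{theorem}\label{main}
Let $A=10^{10}$. If $q$ is prime, then
\[
\sum_{\chi\ne\chi_0}L^*(\chi)^A\ll_{T,\eps}q^{A/6+\eps}.
\]
\end{theorem}

The full analogue of Heath-Brown's theorem would have $A=12$. We know of no
earlier proof for any finite $A$, and we have not optimized the value. We do not
prove \eqref{sought} with $\kappa<1/6$ for any specified character, and we do
not treat growing $T$.

The main new device is the following estimate for the Gauss sums $\tau(\psi)$.

\begin{theorem}\label{gauss}
Let $\eta=10^{-7}$, let $q$ be prime, and let $W$ be any set of at most
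$q^{1/2+\eta}$ characters modulo $q$. For all complex $\alpha_\psi,\beta_\psi$,
\[
\sum_{\psi,\psi'\in W}\alpha_\psi\beta_{\psi'}\tau(\psi\overline{\psi'})
\ll q^{1-\eta}\|\alpha\|_2\|\beta\|_2.
\]
\end{theorem}

Orthogonality gives $q$ in place of $q^{1-\eta}$, and a termwise estimate gives
$q^{1/2}|W|$. The two meet at $|W|=q^{1/2}$. This is the barrier familiar from
the Paley graph problem, and from work on Jacobi sums over arbitrary sets such
as \cite{lzz}. Over $\F_{p^2}$ the theorem is false, as the characters trivial
on $\F_p^\times$ show.

The proof of Theorem~\ref{main} starts from the cubic moment of \cite{ci,py1},
into which we insert an amplifier in the manner of \cite{dfi}. Poisson summation
leads to sums of the shape
$\sum_{\psi,\omega}K(\chi,\psi)|L(1/2,\psi\omega)|^4$, where $\psi$ runs modulo
$q$ and the characters $\omega$, of small conductor, come from the amplifier.
Following an idea of Karatsuba~\cite{kar}, we use high moments to find
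cancellation in $K(\chi,\psi)$ as $\chi$ runs over any set of $q^\theta$
characters. This succeeds outside a set of slightly more than $q^{1/2}$
characters $\psi$. Theorem~\ref{gauss} shows that, on average over $\omega$,
such a set carries little of the fourth moment.

If Theorem~\ref{gauss} failed, there would be an approximate projective
representation of $\F_q$, of dimension about $\sqrt q$, compatible with
dilations. Its commutator pairing would be additive in each of two variables
$u,v$, yet depend only on $u/v$. Weil's bound for Kloosterman sums forces such a
pairing to be trivial, and the dimension is too small for that. The use of
traces and additive energy here is suggested by Guth and Maynard~\cite{gm}. The
use of fourth moments to measure approximate representations is taken from
Gowers and Hatami~\cite{gh}.

\section{Notation}

Throughout, $q$ is a large prime, $e(x)=e^{2\pi ix}$, and $e_c(x)=e(x/c)$. The
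principal character is $\chi_0$, all characters modulo $q$ vanish at $0$, and
$\tau(\psi)=\sum_x\psi(x)e_q(x)$. A bar over a residue denotes its inverse. The
letter $\eps$ is an arbitrarily small positive number, not always the same.
Implied constants may depend on $\eps$ and $T$.

The symbol $\E$ denotes an average, taken over $\F_q$ unless the context says
otherwise. We write $\|\cdot\|_{\rm op}$ and $\|\cdot\|_{\rm HS}$ for the
operator and Hilbert--Schmidt norms. For a kernel $\beta$ on a finite set, put
\[
\|\beta\|_\square^4:=\E\,\beta(z_1,z_2)\overline{\beta(z_3,z_2)}
\beta(z_3,z_4)\overline{\beta(z_1,z_4)}.
\]
This is the sum of the fourth powers of the singular values of the associated
averaging operator. Hence, if $|f|,|f'|\le1$,
\begin{equation}\label{box}
|\E\,\beta(z,z')f(z)f'(z')|\le\|\beta\|_\square\le(\E|\beta|^2)^{1/2}.
\end{equation}
For a primitive character $\Psi$ we put
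\[
Z(\Psi):=\int_{|t|\le q^\eps}|L(1/2+\eps+it,\Psi)|^4\,dt.
\]

\section{Preliminary lemmas}

\begin{lemma}\label{incid}
Let $S\subset\F_q$ have at most $s$ elements, where $1\le s\le q$. The number of
incidences between $S\times S$ and a set of at most $s^2$ lines is
$O(s^{11/4}+s^4/q)$.
\end{lemma}

\begin{proof}
Enlarge the sets to full size. If $s$ is at most a small multiple of $q^{2/3}$,
then the bound $O(s^{11/4})$ is \cite[Theorem 4]{sdz}. Otherwise use the bound
$s^4/q+q^{1/2}s^2$ of Vinh~\cite{vinh}.
\end{proof}

For $\chi^2\ne\chi_0$ and $x\in\F_q^\times$, define
\begin{gather*}
H_\chi(x):=\sum_{\substack{a_1,a_2,b_1,b_2\in\F_q^\times\\a_1a_2=xb_1b_2}}
\chi(a_1)\bar\chi(a_2)e_q(a_1+a_2-b_1-b_2),\\
K(\chi,\psi):=q^{-2}\sum_{x\ne0,1}H_\chi(x)\psi(x-1).
\end{gather*}
Up to normalization, $K$ is the character sum $g(\chi,\psi)$ of \cite{py1}.
A hypergeometric description of that sum was given by Xi~\cite{xi}.

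\begin{lemma}\label{hyp}
We have $\sum_{x\ne0}H_\chi(x)=\chi(-1)q$ and $H_\chi(1)=-q$. If
$\psi\ne\chi_0$, then $|K(\chi,\psi)|\le2$. If $\mathcal A$ is a set of $R$
characters with $\chi^2\ne\chi_0$, and $|x_\chi|\le1$, then for each integer
$k\ge1$,
\begin{equation}\label{moments}
\sum_{\psi\ne\chi_0}\Big|\sum_{\chi\in\mathcal A}x_\chi K(\chi,\psi)\Big|^{2k}
\ll_k qR^k+q^{1/2}R^{2k}.
\end{equation}
\end{lemma}

\begin{proof}
The first sum is $\tau(\chi)\tau(\bar\chi)=\chi(-1)q$. Putting $b_1=a_1t$ and
$b_2=a_2/t$ gives
$H_\chi(1)=\tau(\chi)\tau(\bar\chi)\sum_{t\ne0,1}\chi(-1/t)=-q$.

By \cite[Theorem 8.4.2]{katz1}, $-H_\chi$ is the trace function of a tame,
geometrically irreducible sheaf of rank $2$ and weight $3$, lisse away from
$0,1,\infty$. Its local monodromy is $\chi\oplus\bar\chi$ at $0$, and a unipotent
Jordan block at each of $1$ and $\infty$. Substitute $x=1+y$, twist, and shift.
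We obtain an irreducible perverse sheaf $N_\chi$ of weight $0$ on $\mathbb G_m$,
with trace function $q^{-2}H_\chi(1+y)$ for $y\ne-1$ and $0$ at $y=-1$. It is
unipotent at $0$ and $\infty$, and its only singularity in $\mathbb G_m$ is
$-1$.

We work in Katz's Tannakian category for middle convolution~\cite{katz3}. There
$N_\chi$ has dimension $2$, and every $\psi\ne\chi_0$ is good for it. So
$K(\chi,\psi)$ is the trace of a unitary $2\times2$ matrix.

An irreducible object that is not isomorphic to a nontrivial multiplicative
translate of itself is Lie-irreducible \cite[Chapter 8]{katz3}. This applies to
$N_\chi$. Its dual $N_\chi^\vee=[1/y]^*DN_\chi$ has the same local monodromies
at $0,-1,\infty$. Irreducible tame local systems of rank $2$ with three
singularities are rigid~\cite{katz2}, so $N_\chi$ is geometrically self-dual.
Its geometric Tannakian group is therefore $SL_2$.

Suppose that $N_\chi$ is geometrically the convolution of $N_{\chi'}$ with a
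one-dimensional object. Taking determinants shows that this object has finite
order, so it is punctual \cite[Chapter 8]{katz3}. Thus $N_\chi$ is a translate
of $N_{\chi'}$, and the singularity at $-1$ shows that $\chi'=\chi^{\pm1}$. By
the Goursat--Kolchin--Ribet criterion \cite[Proposition 1.8.2]{katz1}, the
geometric group of a direct sum of $N_\chi$, with distinct pairs
$\{\chi,\bar\chi\}$, is the full product of copies of $SL_2$.

Now expand the left side of \eqref{moments}. There are $O_k(R^k)$ tuples in
which no pair $\{\chi,\bar\chi\}$ occurs exactly once, and each contributes
$O_k(q)$. For any other tuple, let $M$ be the middle convolution of the
corresponding $N_\chi$ and $N_\chi^\vee$. It has no one-dimensional geometric
constituent, hence no punctual one. So $M$ is a shifted middle extension sheaf
of weight $-1$, whose rank is $O_k(1)$ by \cite[Chapter 28]{katz3}. Its trace
function therefore satisfies $t_M\ll_k q^{-1/2}$. The contribution of the tuple
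has modulus at most
\[
\Big|\sum_{\psi\ne\chi_0}\sum_y\psi(y)t_M(y)\Big|
=\Big|(q-1)t_M(1)-\sum_yt_M(y)\Big|\ll_kq^{1/2}.\qedhere
\]
\end{proof}

Next we collect the spectral facts that we need. Let $\chi^4\ne\chi_0$. Let
$\mathcal F_\chi$ consist of the twists $F=f\otimes\chi$ of the Hecke--Maass
newforms $f$ of level $q$ and central character $\bar\chi^2$, together with the
Eisenstein series $F_t$, $t\in\mathbb R$, for which
$L(s,F_t)=L(s+it,\chi)L(s-it,\bar\chi)$. Each $F$ has conductor $q^2$, trivial
central character, and real Hecke eigenvalues. Its root number $\epsilon_F$ is
the parity of $f$, and is $1$ for $F_t$ \cite[\S2]{py1}. We have
$L(1/2,F)\ge0$ by \cite{guo}. Also $|\lambda_F(p)|\le2p^{7/64}$ and
$|\Im t_F|\le7/64$ by \cite{ks}. For an integer $J\ge10$, put
\begin{gather*}
g(x):=x^Je^{-x},\qquad h(t):=c_J\cosh(\pi t)\Gamma(J+2it)\Gamma(J-2it),\\
S_\chi(m,n;c):=\chi(m)\bar\chi(n)\sideset{}{^*}\sum_{a\bmod c}\chi^2(a)e_c(ma-n\bar a),
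\qquad(q\mid c).
\end{gather*}
For $c_J>0$, the function $h$ is positive on the spectrum and decays
exponentially.

\begin{lemma}\label{spec}
There are a constant $c_J>0$ and a positive measure $dF$ on $\mathcal F_\chi$
with the following properties. The mass of each cusp form, and the density at
$F_t$, are $q^{-1}(q(1+|t_F|))^{o(1)}$. For $m,n\ge1$ prime to $q$,
\begin{equation}\label{kuz}
\int\epsilon_Fh(t_F)\lambda_F(m)\lambda_F(n)\,dF
=\sum_{q\mid c}\frac{S_\chi(m,n;c)}{c}\,g\Big(\frac{4\pi\sqrt{mn}}{c}\Big).
\end{equation}
Moreover,
\begin{equation}\label{py}
\int h(t_F)L(1/2,F)^3\,dF\ll q^\eps,\qquad
L(1/2+it,\chi)\ll(q(1+|t|))^{1/6+\eps}.
\end{equation}
The second bound holds for every $\chi\ne\chi_0$.
\end{lemma}

\begin{proof}
Formula \eqref{kuz} is the opposite-sign Kuznetsov formula, with the weights
given in \cite[\S2]{py1}. Indeed, $h(t)$ is a positive multiple of
$\cosh(\pi t)\int_0^\infty K_{2it}(x)g(x)\,dx/x$, and one applies
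Kontorovich--Lebedev inversion. The bounds \eqref{py} are
\cite[Theorem 1.1 and Corollary 1.3]{py1}.
\end{proof}

\section{Gauss sum lemmas}

In the next lemma, $\mathcal H$ is the space of complex $d\times d$ matrices,
with inner product $\langle X,Y\rangle=d^{-1}\tr(XY^*)$ and norm $\|X\|$.

\begin{lemma}\label{rigid}
Let $\rho:\F_q\to\mathcal H$ satisfy $\|\rho(u)\|_{\rm op}\le1$. Suppose that
for each $\lambda\ne0$ there is a unitary matrix $t_\lambda$ with
$\rho(\lambda u)=t_\lambda\rho(u)t_\lambda^*$ for all $u$. Suppose also that
$\E_u|\langle X,\rho(u)\rangle|^2\le\nu\|X\|^2$ for all $X\in\mathcal H$. Define
operators on $\mathcal H$ by
\[
\sigma(u)X:=\rho(u)X\rho(u)^*,\qquad\hat\sigma(\theta):=\E_ue_q(\theta u)\sigma(u).
\]
Then
\[
\Big(d^{-2}\sum_{\theta\in\F_q}\|\hat\sigma(\theta)\|_{\rm op}^4\Big)^{32}
\ll\nu\|\hat\sigma(0)\|_{\rm HS}^2+q^{-1/2}.
\]
\end{lemma}

\begin{proof}
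For $z=(x,y)$ and $z'=(x',y')$ in $\F_q^2$, put
\[
Y(z,z'):=\rho(x-y)^*\rho(x-x')\rho(y'-x')^*,\qquad
\Box(z,z'):=\langle Y(z,z'),\rho(y'-y)^*\rangle.
\]
For $v\in\F_q$, write $z+v=(x+v,y)$ and put
\[
\mathcal K_v(z,z'):=\langle Y(z,z'),Y(z+v,z'+v)\rangle,\qquad
\Theta(v):=\|\mathcal K_v\|_\square^4\in[0,1].
\]
We estimate $\E_v\Theta(v)$ from both sides.

\emph{Lower bound.} The operator $X\mapsto BXB^*$ has trace $|\tr B|^2$. So
Fourier inversion gives
\[
\Delta:=\E|\Box|^2
=d^{-2}\sum_\theta\Tr\big[(\hat\sigma(\theta)^*\hat\sigma(\theta))^2\big]
\ge d^{-2}\sum_\theta\|\hat\sigma(\theta)\|_{\rm op}^4.
\]
Choose $y_0,y_0'$ so that $f(x,x'):=\Box((x,y_0),(x',y_0'))$ satisfies
$\E|f|^2\ge\Delta$. Let $\mathcal R$ be the averaging operator on
$L^2(\F_q;\mathbb C^d)$ with kernel $\overline{f(x,x')}\rho(x-x')$. By the
definition of $f$, we have $\E|f|^2=d^{-1}\tr(U\mathcal RU')$ for certain
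contractions $U':\mathbb C^d\to L^2(\F_q;\mathbb C^d)$ and
$U:L^2(\F_q;\mathbb C^d)\to\mathbb C^d$. H\"older's inequality for Schatten
norms gives
\[
\Delta^4\le d^{-1}\Tr\big[(\mathcal R^*\mathcal R)^2\big]
=\E\,f(x,y)f(y',x')\beta(z,z'),
\]
where $\beta(z,z'):=\overline{f(x,x')f(y',y)}\,\Box(z,z')$. By \eqref{box},
$\|\beta\|_\square^4\ge\Delta^{16}$.

For $\mathbf x,\mathbf y\in\F_q^4$ and $z_i=(x_i,y_i)$, put
\[
\mathbf Y(\mathbf x,\mathbf y):=Y(z_1,z_2)\otimes\overline{Y(z_3,z_2)}\otimes
Y(z_3,z_4)\otimes\overline{Y(z_1,z_4)}\in\mathcal H^{\otimes4}.
\]
Expanding the two box norms, we find that
\[
\|\beta\|_\square^4=\E\,\phi(\mathbf x)\langle\mathbf Y(\mathbf x,\mathbf y),V(\mathbf y)\rangle,
\qquad
\Theta(v)=\E\langle\mathbf Y(\mathbf x,\mathbf y),\mathbf Y(\mathbf x+v,\mathbf y)\rangle,
\]
for some $\phi$ and $V$ with $|\phi|\le1$ and $\|V\|\le1$. Here $v$ is added to
all four coordinates.

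Decompose $\mathbf Y$ and $\phi$ into components $\mathbf Y_\theta$ and
$\phi_\theta$ that are multiplied by $e_q(\theta v)$ under
$\mathbf x\mapsto\mathbf x+v$. Decompose $V$ likewise in $\mathbf y$. Since
$\mathbf Y$ is invariant under simultaneous translation of $\mathbf x$ and
$\mathbf y$, the component $\mathbf Y_\theta$ has frequency $-\theta$ in
$\mathbf y$. With mean-square norms, we therefore have
\[
\Delta^{16}\le\sum_\theta\|\mathbf Y_\theta\|_2\|\phi_{-\theta}\|_2\|V_{-\theta}\|_2
\le\max_\theta\|\mathbf Y_\theta\|_2.
\]
But $\|\mathbf Y_\theta\|_2^2=\E_ve_q(\theta v)\Theta(v)$, and $\Theta\ge0$.
Hence
\begin{equation}\label{lower}
\E_v\Theta(v)\ge\Delta^{32}.
\end{equation}

\emph{Upper bound.} Put $b=x-y$, $u=x-x'$ and $b'=y'-x'$. In these coordinates,
\[
\mathcal K_v=\mathcal K_v(b,u,b')=\langle\sigma(u)w',w\rangle,\qquad
w=\rho(b)\rho(b+v)^*,\quad w'=\rho(b')^*\rho(b'-v).
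\]
So $\mathcal K_v$ is a convolution kernel in $x,x'$. Its Fourier blocks are the
kernels $\langle\hat\sigma(\theta)w',w\rangle$ in $b,b'$. By \eqref{box} and
Parseval's identity,
\[
\Theta(v)\le\sum_\theta p(\theta,v)^2,\qquad\sum_\theta p(\theta,v)\le1,\qquad
p(\theta,v):=\E_{b,b'}|\langle\hat\sigma(\theta)w',w\rangle|^2.
\]
Consider
\[
\Omega(u,v):=\sum_\theta p(\theta,v)e_q(-\theta u)
=\E_{u_1,b,b'}\mathcal K_v(b,u_1+u,b')\overline{\mathcal K_v(b,u_1,b')}.
\]
The product under the last average is
$\langle\Xi(b,b'),\Xi(b+v,b'-v)\rangle$, where
\[
\Xi(b,b'):=\rho(b)^*\rho(u_1+u)\rho(b')^*\otimes\overline{\rho(b)^*\rho(u_1)\rho(b')^*}.
\]
Thus $\Omega$ is positive definite in $v$ as well as in $u$. In particular,
$\Omega(1,v)=\sum_{\theta'}p'(\theta')e_q(\theta'v)$ with $p'\ge0$ and
$\sum p'\le1$.

The dilation hypothesis gives
$\mathcal K_{\lambda v}(\lambda b,\lambda u,\lambda b')=\mathcal K_v(b,u,b')$.
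So $\Omega(u,1)=\Omega(1,1/u)$ for $u\ne0$, and $\Theta(v)$ and $p(0,v)$ are
constant on $v\ne0$. By Parseval's identity and Weil's bound for Kloosterman
sums,
\begin{align*}
\Theta(1)\le\E_u|\Omega(u,1)|^2
&\le\frac1q+\frac1q\sum_{\theta,\theta'}p(\theta,1)p'(\theta')
\sum_{u\ne0}e_q(-\theta u-\theta'/u)\\
&\le p(0,1)+O(q^{-1/2}).
\end{align*}
Finally, let $\{X_j\}$ be an orthonormal basis of $\mathcal H$. Since
$\|w'\|\le1$, we have $p(0,v)\le\E_b\|\hat\sigma(0)^*w\|^2$. Averaging over $v$
makes $b$ and $b_1=b+v$ independent, so
\[
\E_vp(0,v)\le\sum_j\E_{b,b_1}|\langle\rho(b),(\hat\sigma(0)X_j)\rho(b_1)\rangle|^2
\le\nu\|\hat\sigma(0)\|_{\rm HS}^2.
\]
The last two bounds and \eqref{lower} prove the lemma.
\end{proof}

Let $W$ be a set of $d$ characters modulo $q$. For a function $a$ on $\F_q$
that vanishes at $0$ and $-1$, define
\[
a_{\psi,\psi'}:=\frac1{q-1}\sum_xa(x)\psi(x)\overline{\psi'}(x+1),\qquad
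Q(a):=\sum_{\psi,\psi'\in W}|a_{\psi,\psi'}|^2.
\]
For a real function $w$ on characters, put
$\kappa_w(t):=(q-1)^{-1}\sum_\psi w(\psi)\psi(t)$, and write
$\kappa=\kappa_{1_W}$. Then $|\kappa|\le d/(q-1)$ and
$\sum_t|\kappa(t)|^2=d/(q-1)$. Also
\begin{equation}\label{phys}
\sum_{\psi,\psi'}w(\psi)w'(\psi')|a_{\psi,\psi'}|^2
=\sum_{x,y\ne0,-1}a(x)\overline{a(y)}\,\kappa_w\Big(\frac xy\Big)
\overline{\kappa_{w'}\Big(\frac{x+1}{y+1}\Big)}.
\end{equation}
We note for later use that
\begin{equation}\label{two}
\text{if $x\ne y$, any two of }\ x,\ y,\ \frac xy,\ \frac{x+1}{y+1}\ \text{ determine }(x,y).
\end{equation}

We also use three kinds of operators on $\ell^2(\F_q)$. Let $\Pi$ be the
projection onto the span of $W$. Its matrix entries are $\kappa(x/y)$ for
$x,y\ne0$, and it commutes with dilations. Let $n_\theta$ be multiplication by
$e_q(\theta x)$. For $u\ne0$, let $B_u\delta_x:=a(x/u)\delta_{x+u}$. Dilation by
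$\lambda$ conjugates $B_u$ to $B_{\lambda u}$. In the orthonormal basis
$\psi/\sqrt{q-1}$, the operator $\Pi B_u\Pi$ has entries
$\psi\overline{\psi'}(u)a_{\psi,\psi'}$. In particular,
$\|\Pi B_u\Pi\|_{\rm HS}^2=Q(a)$.

\begin{lemma}\label{flat}
Let $\gamma=1/5000$. If $d\le q^{1/2+\gamma}$ and $|a|\le1$, then
$Q(a)\ll q^{1/2-\gamma}$.
\end{lemma}

\begin{proof}
First we reduce the multiplicative energy of $W$. Let $D(\psi)$ be $d^{-2}$
times the number of solutions of $\psi_1\psi_2\overline{\psi_3}=\psi$ in $W^3$.
Then $\kappa_D=(q-1)^2d^{-2}\kappa|\kappa|^2$, so $\sum|\kappa_D|\le1$ and
$\kappa_D(1)=d/(q-1)$. Moreover $\sum|\kappa|\le\sqrt d$. By \eqref{phys} and
\eqref{two}, the pairs $(\psi,\psi')$ with $D(\psi)\ge q^{-1/8}$ or
$D(\psi')\ge q^{-1/8}$ contribute
\[
\ll q^{1/8}(\sqrt d+d^2/q)\ll q^{3/8+\gamma}
\]
to $Q(a)$. We may therefore discard the characters with $D\ge q^{-1/8}$, and
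keep the notation $W,d$ for what remains. Let $r(\xi)$ count the solutions of
$\psi\overline{\psi'}=\xi$ in $W^2$. We now have
\[
E:=\sum_\xi r(\xi)^2\le q^{11/8+3\gamma}.
\]

Suppose, for a contradiction, that $Q:=Q(a)\ge q^{1/2-\gamma}$. We apply
Lemma~\ref{rigid} on the range of $\Pi$, with $\rho(u)=\Pi B_u\Pi$ for $u\ne0$
and $\rho(0)=0$. These are contractions, so $d\ge Q$.

Let $m_\xi$ be the sum of $|a_{\psi,\psi'}|^2$ over the pairs in $W^2$ with
$\psi\overline{\psi'}=\xi$. Parseval's identity in the variable $x/(x+1)$ gives
$m_\xi\le1$. From the matrix entries of $\rho(u)$, we deduce that $\nu=1/d$ is
admissible, and that
\[
\|\hat\sigma(0)\|_{\rm HS}^2=\E_{u,u'}|\tr\rho(u)\rho(u')^*|^2\le\sum_\xi m_\xi^2.
\]
The vectors $\psi(x)\overline{\psi'}(x+1)/\sqrt{q-1}$ have norm at most $1$.
Their mutual inner products are normalized Jacobi sums, of modulus at most
$2q^{-1/2}$. So, by the Hal\'asz--Montgomery inequality, any $M$ of the numbers
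$|a_{\psi,\psi'}|^2$ have sum at most $1+2Mq^{-1/2}$. Therefore
\[
\sum_\xi m_\xi^2=\int_0^1\sum_{m_\xi>s}m_\xi\,ds
\le1+2q^{-1/2}\sum_\xi r(\xi)m_\xi.
\]
By the Cauchy--Schwarz inequality, $\sum m_\xi^2\le2+4E/q$. Hence
\begin{equation}\label{zero}
\nu\|\hat\sigma(0)\|_{\rm HS}^2\ll q^{-1/8+4\gamma}.
\end{equation}

To bound $\hat\sigma(\theta)$ from below, we test it on
$X_\theta:=\Pi n_\theta\Pi$. Write $\rho(u)_{y,x}$ for the entries of $\rho(u)$
in the basis $\{\delta_x\}$. Orthogonality gives
\[
\sum_\theta\tr\big((\hat\sigma(\theta)X_\theta)X_\theta^*\big)
=q\,\E_u\sum_x|\rho(u)_{x+u,x}|^2\ge Q^2/2.
\]
The inequality holds by Cauchy--Schwarz, since
$Q=\sum_x\overline{a(x/u)}\rho(u)_{x+u,x}$ for $u\ne0$. The term $\theta=0$ on
the left is at most $d\le Q^2/4$. For $\theta\ne0$, the entries of $X_\theta$ in
the character basis are Gauss sums divided by $q-1$, so
$\tr X_\theta X_\theta^*\le4d^2/q$. It follows that
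$\E_\theta\|\hat\sigma(\theta)\|_{\rm op}\ge(Q/4d)^2$, and so
\[
d^{-2}\sum_\theta\|\hat\sigma(\theta)\|_{\rm op}^4\ge qd^{-2}(Q/4d)^8\gg q^{-18\gamma}.
\]
Lemma~\ref{rigid} and \eqref{zero} now give $q^{-576\gamma}\ll q^{-1/8+4\gamma}$.
This is false for large $q$, because $580\gamma<1/8$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gauss}]
The matrix of $\Pi n_1\Pi$ is $\tau(\psi\overline{\psi'})/(q-1)$. So it suffices
to show that
\[
\Lambda(\theta):=\tr\big[(\Pi n_\theta\Pi n_{-\theta})^2\big]
\]
is $O(q^{-4\eta})$ at $\theta=1$. Note that $\Lambda\ge0$, and that $\Lambda$ is
constant on $\theta\ne0$.

Take $a(x)=\kappa(1+1/x)$ for $x\ne0,-1$, and let $B_0$ be the diagonal part of
$\Pi$. Then $n_\theta\Pi n_{-\theta}=\sum_ue_q(\theta u)B_u$ and
$B_{-u}=B_u^*$. Summing over $\theta$ gives
$(q-1)\Lambda(1)\le q\sum_u\|\Pi B_u\Pi\|_{\rm HS}^2$, whence
\begin{equation}\label{red}
\Lambda(1)\le qQ(a)+O(d^3/q^2).
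\end{equation}
Write $a=a^\flat+a^\sharp$, where $a^\flat$ keeps the values of modulus at most
$q^{-3/4+\gamma/4}$. Then $Q(a)\le2Q(a^\flat)+2Q(a^\sharp)$, and
Lemma~\ref{flat} gives $Q(a^\flat)\ll q^{-1-\gamma/2}$.

For $Q(a^\sharp)$ we take absolute values in \eqref{phys}. The terms $x=y$
contribute $O(d^3/q^3)$. Values of $|\kappa|$ below $q^{-10}$ are negligible.
Split the four factors into dyadic level sets $S_1,\dots,S_4$, at heights
$\lambda_1,\dots,\lambda_4$. Put $s_i=d/((q-1)\lambda_i^2)$, so that
\[
|S_i|\le s_i,\qquad s_i\gg q^{1/2-\eta},\qquad s_1\ll q^{1+\eta-\gamma/2}.
\]
One choice of level sets contributes
$\ll(d/q)^2N(s_1s_2s_3s_4)^{-1/2}$, where $N$ counts the pairs $x\ne y$ with
\[
x\in S_1,\quad y\in S_2,\quad x/y\in S_3,\quad(x+1)/(y+1)\in S_4.
\]
We claim that $N\ll q^{-\gamma/40}(s_1s_2s_3s_4)^{1/2}$. Let $s=\max s_i$. By
\eqref{two}, $N\le s_is_j$ for all $i\ne j$. This proves the claim if
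$\min s_i\le sq^{-\gamma/20}$.

Otherwise $s\ll q^{1-2\gamma/5}$. Take two solutions $(x,y)$ and $(x,y')$ with
the same $x$, and put $t=x/y\in S_3$ and $t'=(x+1)/(y'+1)\in S_4$. The point
$(y,y')$ lies on the line $ty+1=t'(y'+1)$. Distinct pairs $(t,t')$ give distinct
lines, and the incidence determines $x$. By Cauchy--Schwarz and
Lemma~\ref{incid}, $N^2\ll s(s^{11/4}+s^4/q)$. Hence
$N\ll s^2q^{-\gamma/5}\le q^{-\gamma/10}(s_1s_2s_3s_4)^{1/2}$, which proves the
claim.

Thus $Q(a^\sharp)\ll q^{-1+2\eta-\gamma/40}\log^4q$. Since $\gamma/40=50\eta$,
the theorem follows from \eqref{red}.
\end{proof}

\begin{lemma}\label{sieve}
Let $\mathcal B$ be a set of at most $q^{1/2+\eta}$ nonprincipal characters
modulo $q$. Let $1\le Y\le q^{\eta/4}$, and let $\omega$ run over the primitive
characters of conductor at most $Y$. Then
\[
\sum_{\psi\in\mathcal B}\sum_\omega Z(\psi\omega)\ll q^{1+\eps}Y.
\]
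\end{lemma}

\begin{proof}
Let $N=q^{1+\eps}Y$. By the approximate functional equation
\cite[Theorem 5.3]{ik} and Mellin inversion, $Z(\psi\omega)$ is bounded by
$q^\eps$ times $1$ plus an average of
$|\sum_{n\le\sqrt N}\psi\omega(n)n^{-s}|^4$. Here $\Re s\ge1/2$, and the
averaging measure does not depend on $\psi\omega$. The square of this sum has
length $N$, and its coefficients have $\ell^2$ norm $O(q^\eps)$. By duality, it
suffices to show that
\begin{equation}\label{dual}
\sum_nw(n/N)\Big|\sum_\omega\omega(n)\beta_\omega(n)\Big|^2\ll N\sum_\omega\|b_\omega\|_2^2,
\qquad\beta_\omega:=\sum_{\psi\in\mathcal B}b_\omega(\psi)\psi,
\end{equation}
for all coefficients $b_\omega(\psi)$. We choose $w\ge1_{[0,1]}$ to be a
Schwartz function with $\hat w$ supported in $[-1,1]$.

Expand the square. The terms $\omega=\omega'$ are acceptable by orthogonality
modulo $q$, since $N\ge q$. If $\omega\ne\omega'$, then
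$\omega\overline{\omega'}$ is nonprincipal to a modulus $m\le Y^2$. So it is a
combination of the functions $e_m(jn)$, $0<j<m$, with coefficients of modulus at
most $1$. Write $\beta_\omega\overline{\beta_{\omega'}}(n)=\sum_{h\bmod q}c_he_q(hn)$.
For $h\ne0$, Theorem~\ref{gauss} gives
\[
c_h=\frac1q\sum_{\psi,\psi'}b_\omega(\psi)\overline{b_{\omega'}(\psi')}\,
\bar\psi\psi'(-h)\tau(\psi\overline{\psi'})\ll q^{-\eta}\|b_\omega\|_2\|b_{\omega'}\|_2.
\]
The sum $\sum_nw(n/N)e(n(j/m+h/q))$ is $O(N)$, and it vanishes unless $j/m+h/q$
is within $1/N$ of an integer. For each $j$ this leaves $O(1)$ values of $h$,
none of them zero. There are at most $Y^2$ characters $\omega$. So the terms
$\omega\ne\omega'$ contribute $O(NY^4q^{-\eta}\sum\|b_\omega\|_2^2)$, which
proves \eqref{dual}.
\end{proof}

\section{Proof of Theorem~\ref{main}}

Fix $0<\delta<1/A$. We will show that, for large $q$,
\begin{equation}\label{count}
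\#\{\chi\ne\chi_0:L^*(\chi)\ge q^{1/6-\delta}\}\le2q^{A\delta}+4.
\end{equation}
Put $\alpha=A\delta$ and $P=q^{100\delta}=q^{\eta\alpha/10}$. Implied constants
may now depend on $\delta$. We take $\eps$ small in terms of $\delta$, and then
$J$ large in terms of $\eps$. Let $\mathcal X$ be the set of characters of one
given parity with $\chi^4\ne\chi_0$. Let $\mathcal L$ be the set of products of
two distinct primes in $(P,2P]$.

\subsection{The twisted cubic moment}
For $\chi\in\mathcal X$ and $\ell\in\mathcal L$, define
\[
\mu_F(\ell):=\prod_{p\mid\ell}(\lambda_F(p)-2p^{-1/2}),\qquad
\mathcal M_\chi(\ell):=\int h(t_F)\mu_F(\ell)L(1/2,F)^3\,dF.
\]
In this subsection and the next two, we prove that
\begin{equation}\label{recip}
\mathcal M_\chi(\ell)=\mathcal C(\ell)+\sum_{\psi\ne\chi_0}K(\chi,\psi)b_\ell(\psi)+O(q^{-1}),
\end{equation}
where $\mathcal C(\ell)$ and $b_\ell(\psi)$ do not depend on
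$\chi\in\mathcal X$, and
\begin{equation}\label{bbound}
b_\ell(\psi)\ll\frac{q^\eps}{q\sqrt\ell}\sum_\omega Z(\psi\omega).
\end{equation}
Here $\omega$ runs over the primitive characters of conductor dividing $\ell$.
We will never need to evaluate $\mathcal C(\ell)$.

Let $L_p(x)=(1-\lambda_F(p)x+x^2)^{-1}$ for $p\ne q$. The identities
$L_p'=(\lambda_F(p)-2x)L_p^2$ and $(xL_p)'=(1-x^2)L_p^2$ show that
\[
L(s,F)^2\prod_{p\mid\ell}(\lambda_F(p)-2p^{-s})
=\sum_{(d,q\ell)=1}\sum_{n_2,n_3}\frac{\lambda_F(\ell n_2n_3)}{(d^2n_2n_3)^s}.
\]
This function and $L(s,F)$ are entire. We evaluate both at $s=1/2$ by inserting
the weight $e^{-n/X}$, with $X=q^{20}$, into their Dirichlet series. Shifting
the Mellin integral to $\Re s=0$ shows that the resulting error in
$\mathcal M_\chi(\ell)$ is $O(q^{-1})$. Since
$\epsilon_FL(1/2,F)=L(1/2,F)$, formula \eqref{kuz} applies. Up to $O(q^{-1})$,
$\mathcal M_\chi(\ell)$ equals
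\begin{equation}\label{geom}
\sum_{(d,q\ell)=1}\frac1d\sum_{n_1,n_2,n_3}
\frac{e^{-(n_1+d^2n_2n_3)/X}}{\sqrt{n_1n_2n_3}}
\sum_{q\mid c}\frac{S_\chi(n_1,\ell n_2n_3;c)}{c}\,
g\Big(\frac{4\pi\sqrt{\ell n_1n_2n_3}}{c}\Big).
\end{equation}

\subsection{Sum over $q^2\mid c$}
Let $q\nmid mn$. In $S_\chi(m,n;c)$, replace $a$ by $a(1+jc/q)$ and average over
$j$ modulo $q$. Only the terms with $ma+n\bar a\equiv0\pmod q$ survive. For
these, $\chi(m)\bar\chi(n)\chi^2(a)=\chi(-1)$. So this part of \eqref{geom} is
the same for all $\chi\in\mathcal X$, and we put it into $\mathcal C(\ell)$.

\subsection{Sum over $c=qr$ with $q\nmid r$}
Put $\Kl(z):=\sum_{ab=z}\chi(a)\bar\chi(b)e_q(a+b)$ for $z\in\F_q^\times$, and
$\Kl(0):=0$. The Chinese remainder theorem gives
\[
S_\chi(m,n;qr)=\chi(-1)\Kl(-mn\bar r^2)\,S(m\bar q,-n\bar q;r),
\]
where $S$ is the ordinary Kloosterman sum. Use smooth dyadic partitions to
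localize $n_i\asymp N_i$ and $c\asymp C$, and put $N=N_1N_2N_3$. By trivial
estimates, with $J$ large, we may assume that $d,N\le X^3$ and
\begin{equation}\label{range}
q^{-\eps}\le\sqrt{\ell N}/C\le q^\eps.
\end{equation}
The sum over $d$ and over the dyadic pieces then costs $q^\eps$.

Poisson summation in $n_1,n_2,n_3$ modulo $qr$ transforms one piece into
\begin{equation}\label{piece}
\frac{\sqrt N}{C}\sum_{q\nmid r}\frac1{(qr)^3}\sum_{\mathbf m\in\mathbb Z^3}
G_qG_r\,U(\mathbf m,r),
\end{equation}
where
\begin{align*}
G_q&:=\chi(-1)\sum_{\mathbf x\bmod q}\Kl(-\ell\bar r^2x_1x_2x_3)\,e_q(\bar r\,\mathbf m\cdot\mathbf x),\\
G_r&:=\sum_{\mathbf x\bmod r}S(\bar qx_1,-\bar q\ell x_2x_3;r)\,e_r(\bar q\,\mathbf m\cdot\mathbf x).
\end{align*}
The weight $U$ is bounded, independent of $\chi$, and supported on
$r\asymp C/q$. It is negligible unless $|m_i|\le q^\eps C/N_i$ for each $i$. In
that range, each derivative $m_i\partial_{m_i}$ or $r\partial_r$ costs at most
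$q^\eps$.

Put $M=m_1m_2m_3$. If $q\mid m_i$ for some $i$, then the sum over $x_i$ in $G_q$
is either zero or $\sum_z\Kl(z)=\chi(-1)q$. These terms go into
$\mathcal C(\ell)$. If $q\nmid M$, put $y=-M\overline{\ell r}\bmod q$ and change
variables to $\bar rm_ix_i$. This gives
$G_q=\chi(-1)\sum_{x\ne0}H_\chi(x)e_q(yx)$. Expanding $e_q(y(x-1))$ in
multiplicative characters, we obtain
\begin{equation}\label{Gq}
G_q=\chi(-1)e_q(y)\Big(c_0+\frac{q^2}{q-1}\sum_{\psi\ne\chi_0}\tau(\bar\psi)\psi(y)K(\chi,\psi)\Big).
\end{equation}
Here $c_0=H_\chi(1)-(q-1)^{-1}\sum_{x\ne0,1}H_\chi(x)$. By Lemma~\ref{hyp},
$c_0$ depends only on $\chi(-1)$, so its contribution also goes into
$\mathcal C(\ell)$. The sum over $\psi$ defines $b_\ell(\psi)$ and gives
\eqref{recip}. It remains to prove \eqref{bbound}.

Write $\ell_0=(\ell,r)$, $\ell=\ell_0\ell_1$ and $r=\ell_0r'$. Since $\ell$ is
squarefree, $(\ell_1,r)=1$. In $G_r$, sum first over $x_1$, then over $x_3$, and
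then over $x_2$. We find that $G_r=0$ unless $(m_1,r)=1$, $m_2=\ell_0m_2'$ and
$m_3=\ell_0m_3'$. In that case, with $M'=m_1m_2'm_3'$,
\[
G_r=\ell_0r^2e_{r'}(-M'\overline{q\ell_1}),\qquad y\equiv-M'\overline{\ell_1r'}\pmod q.
\]
Additive reciprocity gives
\[
e_q(y)\,e_{r'}(-M'\overline{q\ell_1})=e_{\ell_1}(M'\overline{qr'})\,e\big(-M/(\ell qr)\big).
\]
By \eqref{range}, $M/(\ell qr)\ll q^\eps$, so we absorb the last factor into
$U$. Write $\ell_1=\ell_2\ell_3$ with $\ell_2=(M',\ell_1)$. Then
\[
e_{\ell_1}(M'\overline{qr'})=\frac1{\varphi(\ell_3)}\sum_{\omega\bmod\ell_3}
\tau(\bar\omega)\,\omega(M'\overline{\ell_2qr'}),\qquad|\tau(\bar\omega)|\le\sqrt{\ell_3}.
\]

Fix $\ell_0,\ell_2,\ell_3,\omega$ and the signs of the $m_i$, and put
$\Psi=\psi\omega$. Localize the $|m_i|$ dyadically, and separate the variables
in $U$ by Mellin inversion. This produces the Dirichlet series
\[
\sum_{\substack{m_1,m_2',m_3',r'\ge1,\ \ell_2\mid M'\\(m_1,\ell_0r')=(r',\ell_2)=1}}
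\frac{\Psi(M')\overline\Psi(r')}{m_1^{s_1}m_2'^{\,s_2}m_3'^{\,s_3}r'^{\,s_4}}.
\]
Apart from the Euler factors at primes dividing $q\ell$, it equals
\[
L(s_1,\Psi)L(s_2,\Psi)L(s_3,\Psi)L(s_4,\overline\Psi)/\zeta(s_1+s_4).
\]
Since $\psi\ne\chi_0$, we may move to $\Re s_i=1/2+\eps$ without crossing a
pole. There the Euler factors are $O(p^{-1/2})$ for $p\mid\ell_2$, and $O(1)$
for the other $p\mid q\ell$. The integrals may be truncated at
$|\Im s_i|\le q^\eps$.

The coefficient in front, from \eqref{piece}, \eqref{Gq} and $G_r$, is
$O(\ell_0\sqrt N/(C^2\sqrt q))$. The Mellin transform contributes
$q^\eps|M'r'|^{1/2}\ll q^\eps C^2/\sqrt{qN\ell_0^3}$. So the contribution to
$b_\ell(\psi)$ is
\[
\ll q^\eps\cdot\frac{\ell_0\sqrt N}{C^2\sqrt q}\cdot\frac{C^2}{\sqrt{qN\ell_0^3}}
\cdot\frac{Z(\psi\omega^*)}{\sqrt{\ell_2\ell_3}}
=\frac{q^\eps Z(\psi\omega^*)}{q\sqrt\ell},
\]
where $\omega^*$ is the primitive character inducing $\omega$. This proves
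\eqref{bbound}.

\subsection{Sum over $\psi$}
Let $\mathcal A\subset\mathcal X$ be any set of $R\ge q^\alpha$ characters. We
claim that
\begin{equation}\label{compare}
\frac1R\sum_{\chi\in\mathcal A}\sum_{\ell\in\mathcal L}
|\mathcal M_\chi(\ell)-\mathcal C(\ell)|\ll q^\eps P.
\end{equation}
Remove the absolute values using numbers $x_{\chi,\ell}$ of modulus $1$, and put
$\Sigma_\ell(\psi):=R^{-1}\sum_{\chi\in\mathcal A}x_{\chi,\ell}K(\chi,\psi)$. By
\eqref{recip}, it suffices to bound
$\sum_\ell\sum_\psi|\Sigma_\ell(\psi)b_\ell(\psi)|$.

Let $\mathcal B$ be the set of $\psi\ne\chi_0$ with $|\Sigma_\ell(\psi)|>P^{-2}$
for some $\ell\in\mathcal L$. Take $k=\lceil1/(2\alpha)\rceil$, so that
$k\le1/\alpha$ and $R^k\ge q^{1/2}$. Then \eqref{moments} gives
\[
|\mathcal B|\ll q^{1/2}P^{4k+2}\le q^{1/2+3\eta/5}.
\]
The classical fourth moment bound and \eqref{bbound} give
$\sum_\psi|b_\ell(\psi)|\ll q^\eps\sqrt\ell$. So the characters outside
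$\mathcal B$ contribute $\ll q^\eps P^{-2}\cdot P^2\cdot P=q^\eps P$.

On $\mathcal B$ we use $|\Sigma_\ell(\psi)|\le2$. The conductor of $\omega$ in
\eqref{bbound} lies in $(Y/4,Y]$ for some $Y\in\{1,2P,4P^2\}$, and it divides
$O(P^2/Y)$ members of $\mathcal L$. Since $4P^2\le q^{\eta/4}$,
Lemma~\ref{sieve} bounds the contribution of $\mathcal B$ by
\[
\ll\frac{q^\eps}{qP}\sum_Y\frac{P^2}{Y}\cdot qY\ll q^\eps P.
\]
This proves \eqref{compare}.

\subsection{Amplification}
For real numbers $x=(x_p)$ with $|x_p|\le1$, indexed by the primes in $(P,2P]$,
put
\[
\mathcal N_\chi(x):=\int h(t_F)L(1/2,F)^3\Big(\sum_px_p\mu_F(p)\Big)^2dF.
\]
The integrand is nonnegative. Since $\sum_p\mu_F(p)^2\ll P^{1+7/32}$, the first
bound in \eqref{py} gives
\begin{equation}\label{expand}
\mathcal N_\chi(x)=\sum_{p\ne p'}x_px_{p'}\mathcal M_\chi(pp')+O(P^{5/4}).
\end{equation}

We first average over all of $\mathcal X$, and show that
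\begin{equation}\label{avg}
\E_{\chi\in\mathcal X}\mathcal N_\chi(x)\ll q^\eps P.
\end{equation}
The Eisenstein series contribute $O(q^{-2/3+\eps}P^2)$, by \eqref{py} and the
fourth moment bound. Each cusp form is a newform of level $q^2$ and trivial
character, and it occurs for at most two $\chi$. For these newforms, the
spectral large sieve \cite[Theorem 2]{di} gives
\[
\sum_{|t_F|\le H}\Big|\sum_{n\le N}a_n\lambda_F(n)\Big|^2
\ll(qHN)^\eps(q^2H^2+N)\sum_n|a_n|^2,\qquad(H\ge1).
\]
Together with the approximate functional equation and the Hecke relations, this
yields
\[
\sum_{|t_F|\le H}L(1/2,F)^4\ll q^{2+\eps}H^{O(1)},\qquad
\sum_{|t_F|\le H}\Big|\sum_px_p\mu_F(p)\Big|^8\ll q^{2+\eps}H^{O(1)}P^4.
\]
Now \eqref{avg} follows from H\"older's inequality, the decay of $h$, and the
size of the weights in Lemma~\ref{spec}.

Suppose that \eqref{count} fails. Then, for one of the two parities, there is a
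set $\mathcal A\subset\mathcal X$ of at least $q^\alpha$ characters with
$L^*(\chi)\ge q^{1/6-\delta}$. Apply \eqref{compare} to $\mathcal A$ and to
$\mathcal X$. We obtain a character $\chi\in\mathcal A$ with
\[
\sum_{\ell\in\mathcal L}\big|\mathcal M_\chi(\ell)-\E_{\chi'\in\mathcal X}\mathcal M_{\chi'}(\ell)\big|\ll q^\eps P.
\]
By \eqref{expand} and \eqref{avg}, this character satisfies
\begin{equation}\label{upper}
\mathcal N_\chi(x)\ll P^{5/4}\qquad\text{for every }x.
\end{equation}

On the other hand, \eqref{py}, convexity and Cauchy's estimate give
$L'(1/2+it,\chi)\ll q^{1/6+\eps}$ for $|t|\le T$. So there is an interval
$I\subset[-T,T]$, of length $q^{-\delta-\eps}$, on which
$|L(1/2+it,\chi)|\ge q^{1/6-\delta}/2$. Since
$\lambda_{F_t}(p)=2\Re(\chi(p)p^{-it})$, we have
$\int_I|\lambda_{F_t}(p)|\,dt\gg|I|^2$ for each $p$. Moreover
$|I|\ge P^{-1/4}$. Hence, for some $t_1\in I$,
\[
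\sum_p|\mu_{F_{t_1}}(p)|\gg|I|P/\log P.
\]
Let $x_p$ be the sign of $\mu_{F_{t_1}}(p)$. The function
$t\mapsto\sum_px_p\mu_{F_t}(p)$ has derivative $O(P)$. So it is
$\gg|I|P/\log P$ on a subinterval of $I$ of length $\gg|I|/\log P$. Recall that
$L(1/2,F_t)=|L(1/2+it,\chi)|^2$. Keeping only these Eisenstein series in
$\mathcal N_\chi(x)$, we get
\[
\mathcal N_\chi(x)\gg q^{-1-\eps}\cdot q^{1-6\delta}\cdot|I|^3P^2\gg q^{-9\delta-\eps}P^2.
\]
This contradicts \eqref{upper}, because $P^{3/4}=q^{75\delta}$. Thus
\eqref{count} holds.

\subsection{Summary}
Fix an integer $n\ge2$ and put $\delta_j=j/(An)$. The characters with
$L^*(\chi)<q^{1/6-\delta_{n-1}}$ contribute at most $q^{A/6+1/n}$ to the sum in
Theorem~\ref{main}. By \eqref{count}, those with
$q^{1/6-\delta_{j+1}}\le L^*(\chi)<q^{1/6-\delta_j}$ contribute
$O(q^{A/6+1/n})$, for each $1\le j\le n-2$. By \eqref{count} and \eqref{py},
those with $L^*(\chi)\ge q^{1/6-\delta_1}$ contribute $O(q^{A/6+1/n+\eps})$.
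Taking $n$ large proves the theorem.

\section{Proof of Corollary~\ref{cor}}

Each exceptional nonprincipal character contributes at least
$q^{A/6-\theta/10}$ to the sum in Theorem~\ref{main}. So there are
$O(q^{\theta/10+\eps})$ of them. Taking $\eps=\theta/2$ proves the corollary.

\begin{thebibliography}{99}

\bibitem{blt} M. B. Barban, Yu. V. Linnik, and N. G. Tshudakov, \emph{On prime
numbers in an arithmetic progression with a prime-power difference}, Acta Arith.
9 (1964).

\bibitem{burgess} D. A. Burgess, \emph{On character sums and $L$-series. II},
Proc. London Math. Soc. 13 (1963).

\bibitem{ci} J. B. Conrey and H. Iwaniec, \emph{The cubic moment of central
values of automorphic $L$-functions}, Ann. of Math. 151 (2000).

\bibitem{dfp} A. de Faveri and M. Pandey, \emph{The sixth moment of the Riemann
zeta function}, arXiv:2610.01035.

\bibitem{di} J.-M. Deshouillers and H. Iwaniec, \emph{Kloosterman sums and
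Fourier coefficients of cusp forms}, Invent. Math. 70 (1982).

\bibitem{dfi} W. Duke, J. Friedlander, and H. Iwaniec, \emph{Bounds for
automorphic $L$-functions}, Invent. Math. 112 (1993).

\bibitem{gh} W. T. Gowers and O. Hatami, \emph{Inverse and stability theorems
for approximate representations of finite groups}, Sb. Math. 208 (2017).

\bibitem{guo} J. Guo, \emph{On the positivity of the central critical values of
automorphic $L$-functions for $GL(2)$}, Duke Math. J. 83 (1996).

\bibitem{gm} L. Guth and J. Maynard, \emph{New large value estimates for
Dirichlet polynomials}, arXiv:2405.20552.

\bibitem{hb1} D. R. Heath-Brown, \emph{Hybrid bounds for Dirichlet
$L$-functions}, Invent. Math. 47 (1978).

\bibitem{hb2} D. R. Heath-Brown, \emph{The twelfth power moment of the Riemann
zeta-function}, Quart. J. Math. 29 (1978).

\bibitem{hiary} G. A. Hiary, \emph{An explicit hybrid estimate for
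$L(1/2+it,\chi)$}, arXiv:1510.00950.

\bibitem{irving} A. J. Irving, \emph{Estimates for character sums and Dirichlet
$L$-functions to smooth moduli}, arXiv:1503.07156.

\bibitem{ik} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, AMS,
2004.

\bibitem{kar} A. A. Karatsuba, \emph{The distribution of values of Dirichlet
characters on additive sequences}, Soviet Math. Dokl. 44 (1992).

\bibitem{katz1} N. M. Katz, \emph{Exponential sums and differential equations},
Princeton, 1990.

\bibitem{katz2} N. M. Katz, \emph{Rigid local systems}, Princeton, 1996.

\bibitem{katz3} N. M. Katz, \emph{Convolution and equidistribution}, Princeton,
2012.

\bibitem{ks} H. Kim and P. Sarnak, Appendix 2 to H. Kim, \emph{Functoriality for
the exterior square of $GL_4$ and the symmetric fourth of $GL_2$}, J. Amer.
Math. Soc. 16 (2003).

\bibitem{lzz} Q. Lu, W. Zheng, and Z. Zheng, \emph{On the distribution of Jacobi
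sums}, J. Reine Angew. Math. 741 (2018).

\bibitem{mz} X. Miao and H. Zhang, \emph{Sixth and twelfth moments of Dirichlet
$L$-functions in prime power moduli}, arXiv:2611.24820.

\bibitem{mil} D. Mili\'cevi\'c, \emph{Sub-Weyl subconvexity for Dirichlet
$L$-functions to prime power moduli}, Compos. Math. 152 (2016).

\bibitem{mw} D. Mili\'cevi\'c and D. White, \emph{Twelfth moment of Dirichlet
$L$-functions to prime power moduli}, arXiv:1908.04833.

\bibitem{nunes} R. M. Nunes, \emph{The twelfth moment of Dirichlet $L$-functions
with smooth moduli}, arXiv:1802.05180.

\bibitem{openai} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free
half-plane $\Re s>7/8$}, preprint, 2026.

\bibitem{py1} I. Petrow and M. P. Young, \emph{The Weyl bound for Dirichlet
$L$-functions of cube-free conductor}, Ann. of Math. 192 (2020).

\bibitem{py2} I. Petrow and M. P. Young, \emph{The fourth moment of Dirichlet
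$L$-functions along a coset and the Weyl bound}, Duke Math. J. 172 (2023).

\bibitem{sdz} S. Stevens and F. de Zeeuw, \emph{An improved point-line incidence
bound over arbitrary fields}, Bull. Lond. Math. Soc. 49 (2017).

\bibitem{vinh} L. A. Vinh, \emph{The Szemer\'edi--Trotter type theorem and the
sum-product estimate in finite fields}, European J. Combin. 32 (2011).

\bibitem{xi} P. Xi, \emph{A double character sum of Conrey--Iwaniec and
Petrow--Young}, preprint, 2023.

\end{thebibliography}
\end{document}
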